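\documentclass[12pt]{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathds{1}}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}

\title{Beliaev's Correction to the Bogoliubov Spectrum beyond the Gross-Pitaevskii Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider $N$ bosons on the unit torus, interacting through a potential with scattering length $\mathfrak aN^{\kappa-1}$. For every $0<\kappa<\frac23$ we determine the low lying excitation energies one order beyond Bogoliubov theory: they are the Bogoliubov energies multiplied by $1+\frac{8}{\sqrt\pi}\sqrt{\mathfrak a^3N^{3\kappa-2}}$, as predicted by Beliaev. In particular, the error in Bogoliubov's formula is exactly of the order $N^{2\kappa-1}$, and it tends to zero if and only if $\kappa<\frac12$.
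\end{abstract}

\section{Introduction}
Let $V\in L^1(\mathbb R^3)$ be non-negative, radially symmetric decreasing and compactly supported, with scattering length $\mathfrak a>0$. This article is concerned with the operator
\begin{align*}
H_{N,\kappa}:=\sum_{i=1}^N(-\Delta_{x_i})+\sum_{i<j}N^{2-2\kappa}V\big(N^{1-\kappa}(x_i-x_j)\big)
\end{align*}
on symmetric functions of $N$ points in the three-dimensional unit torus. The gas parameter is $\mathfrak a^3N^{3\kappa-2}$, so the gas is dilute for $\kappa<\frac23$. The value $\kappa=0$ gives the Gross-Pitaevskii regime and $\kappa=\frac23$ the thermodynamic limit. We write $E_{N,\kappa}=E^{(1)}_{N,\kappa}\leq E^{(2)}_{N,\kappa}\leq\dots$ for the eigenvalues, and $0=\lambda^{(1)}_{N,\kappa}\leq\lambda^{(2)}_{N,\kappa}\leq\dots$ for the numbers
\begin{align*}
\sum_{k\in2\pi\mathbb Z^3\setminus\{0\}}m_k\sqrt{|k|^4+16\pi\mathfrak aN^\kappa|k|^2},\qquad m_k\in\mathbb N_0,
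\end{align*}
both counted with multiplicity.

According to Bogoliubov \cite{B}, these numbers approximate the excitation energies. After the mean-field case had been settled in \cite{S}, this was proved for $\kappa=0$ in \cite{BBCS} and for very small $\kappa$ in \cite{BCS}. The result closest to ours is due to Brooks \cite[Theorem 2]{Br}. Under the above assumptions on $V$ it states that, for $0\leq\kappa<\frac18$ and fixed $d$,
\begin{align}
\label{Eq:Brooks}
E^{(d)}_{N,\kappa}-E_{N,\kappa}=\lambda^{(d)}_{N,\kappa}+O\big(N^{-\tau}\big),\qquad\tau=\tfrac52\big(\tfrac18-\kappa\big).
\end{align}
The first correction to Bogoliubov's dispersion relation was computed diagrammatically by Beliaev \cite{Bel}. At small momenta it agrees with the macroscopic speed of sound obtained from the Lee-Huang-Yang energy \cite{LHY}, see also \cite{GN}. Rigorous expansions of the spectrum beyond Bogoliubov theory are known in the mean-field regime \cite{BPS}, and the phonon dispersion at weak coupling and high density has recently been studied perturbatively in \cite{DP}. We derive Beliaev's correction for the eigenvalues of the dilute gas, in the whole range between the Gross-Pitaevskii regime and the thermodynamic limit.

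\begin{thm}
\label{Th:Main}
There is a $c_0>0$ such that for all $0<\kappa<\frac23$ and $d\in\mathbb N$, with $\gamma:=c_0\min\{\kappa,\frac23-\kappa\}$,
\begin{align*}
E^{(d)}_{N,\kappa}-E_{N,\kappa}=\lambda^{(d)}_{N,\kappa}\left[1+\frac{8}{\sqrt\pi}\sqrt{\mathfrak a^3N^{3\kappa-2}}\,\Big(1+O_{N\to\infty}\big(N^{-\gamma}\big)\Big)\right].
\end{align*}
\end{thm}

Expanding $\lambda^{(d)}_{N,\kappa}$ in the correction term gives the optimal exponent and the optimal range in \Eq{Eq:Brooks}.

\begin{cor}
Let $0<\kappa<\frac23$ and $d\geq2$, and let $p_d$ be the $d$-th smallest of the numbers $\sum_km_k|k|$. Then
\begin{align*}
E^{(d)}_{N,\kappa}-E_{N,\kappa}-\lambda^{(d)}_{N,\kappa}=32\,\mathfrak a^2p_d\,N^{2\kappa-1}\big(1+o_{N\to\infty}(1)\big).
\end{align*}
Thus \Eq{Eq:Brooks} holds with $\tau=1-2\kappa$ and with no larger exponent.
\end{cor}

We make no claim about the endpoints $\kappa=0$ and $\kappa=\frac23$. In particular, the proof needs the volume to be polynomial in the inverse gas parameter, and it does not reach the thermodynamic limit.

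We use three results on the Bose gas. The first is \Eq{Eq:Brooks} at a single small value of $\kappa$, which serves only to count multiplicities. The second is the Lee-Huang-Yang formula for the thermodynamic energy density at scattering length $a$: for some $\eta_0>0$,
\begin{align}
\label{Eq:LHY}
e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+O\big((\rho a^3)^{\frac12+\eta_0}\big)\Big).
\end{align}
The lower bound is \cite[Theorem 1.3]{FS}. The upper bound goes back to \cite{YY}; it is proved for $V\in L^3$ in \cite{BaCS} and for general $V$ in \cite[Theorem 1.1]{BBCOS}. The third is the Lieb-Yngvason bound \cite[Theorem 2.4]{LSSY}: the Neumann energy of $n$ particles in a cube of side $\ell$ is at least $4\pi an^2\ell^{-3}(1-CY^{1/17})$, provided $Y:=na^3\ell^{-3}$ is small and $\ell/a\geq CY^{-6/17}$.

For most $\kappa$ the correction in Theorem \ref{Th:Main} is far below the precision to which $E_{N,\kappa}$ is known, so we work with equations of motion instead of diagonalizing $H_{N,\kappa}$. Sections \ref{Sec:Few} and \ref{Sec:Many} derive them from a cluster expansion of a short step of the heat semigroup. Section \ref{Sec:Reduction} uses them to express all local observables through a few slow variables. In Section \ref{Sec:Waves} we show that every excited state is connected to a lower one by a density wave, and in Section \ref{Sec:Sound} we compute the frequency of this wave.

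Several of the tools are classical. Cluster expansions for Brownian paths are due to Ginibre \cite{G}, and we use the tree bound of Penrose \cite{Pe} and the exponential weights of Davies \cite{D}. Avoiding infrared divergences by working with phase gradients is Popov's idea \cite{Po}. The reduction to slow variables is modelled on the Boltzmann-Gibbs principle \cite{KL}, and the relation between phonon velocity and compressibility is that of \cite{GN}.

\section{The few-body Problem}
\label{Sec:Few}
We choose units in which the healing length is slightly larger than one. For a small $\nu>0$ let $L:=\lceil N^{(\kappa+\nu)/2}\rceil$, and dilate the torus to side length $L$. This turns $L^{-2}H_{N,\kappa}$ into $H=\sum_i(-\Delta_i)+\sum_{i<j}U(x_i-x_j)$, where $U$ has scattering length $a:=\mathfrak aLN^{\kappa-1}$, and its range and $L^1$-norm are $O(a)$. We set
\begin{align*}
\rho:=\frac N{L^3},\qquad\eps:=\frac1\rho,\qquad g:=8\pi\rho a\asymp N^{-\nu},\qquad M:=\lceil\nu^{-2}\rceil,
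\end{align*}
so that $\sqrt{\rho a^3}=(g/8\pi)^{3/2}\eps$. The ground state energy of $n$ particles is denoted by $E_n$. Until Subsection \ref{Sub:Proof} we only use that $g\asymp N^{-\nu}$ and that $L$ and $\rho$ lie between fixed positive powers of $N$. All results therefore apply also to nearby particle numbers and to polynomially larger tori, and they are uniform for $\kappa$ in compact subsets of $(0,\frac23)$.

We write $X\lesssim Y$ if $|X|\leq C(\log N)^CY$ with $C$ allowed to depend on $\nu$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\leq N^{o(1)}Y$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. Lemmata \ref{Lem:Kernels}, \ref{Lem:Apriori}, \ref{Lem:SD} and \ref{Lem:Small} hold for each fixed small $\nu$. Everywhere else we let $\nu\to0$, by a diagonal argument, so slowly that they remain valid and that the factors hidden in $\lesssim$ are $g^{-o(1)}$. Then $g^{-1}\prec1$, and $g^M$ is negligible.

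Define the connected kernels $W_m$ by writing the heat kernel of $n$ distinguishable particles as a sum over partitions $\pi$ of $\{1,\dots,n\}$,
\begin{align}
\label{Eq:Clusters}
e^{-tH}(x;y)=\sum_\pi\prod_{B\in\pi}W_{|B|}(t;x_B;y_B).
\end{align}
In particular, $W_1=p_t$ is the free heat kernel. The two lemmata of this section are proved in Appendix \ref{App:Kernels}.

\begin{lem}
\label{Lem:Kernels}
Let $\frac12\leq t\leq2$.

(a) For all $m$, if $j\geq1$ of the $2m$ variables are fixed, the integral of $|W_m|$ over the others is at most $C^mm!\,a^{m-j}$.

(b) For fixed $m$, up to pointwise negligible errors, $W_m$ is supported where all $2m$ points are within distance $\lesssim1$, and
\begin{align*}
W_m\lesssim a^{m-1}\sum_{\mathrm{trees}}\ \prod_{\{i,j\}\in\mathrm{tree}}\big(|x_i-x_j|^{-1}+|y_i-y_j|^{-1}\big).
\end{align*}

(c) With an additional factor $g^{-m/4}$, the same bounds hold for the first derivatives of $W_m(t;x_1+w,\dots,x_m+w;y)$ in $t$ and $w$ at $(t,w)=(1,0)$.
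\end{lem}

By (b), the $L^2$-norm of $\rho^{m-1}W_m$ with one variable fixed is $\lesssim g^{m-1}$. For $m\leq M$ we replace $W_m$, at negligible cost, by the kernel on $\mathbb R^3$ cut off to configurations of diameter $\lesssim1$. We then define
\begin{align*}
\cW(\beta,\alpha):=\sum_{m=1}^M\frac{e^{m\mu}\rho^{m-1}}{m!}\int W_m(1;x;y)\prod_{i=1}^m\beta(x_i)\alpha(y_i)\,\mathrm dx\,\mathrm dy,
\end{align*}
where $\mu=O(g)$ is chosen such that $\delta\cW/\delta\beta=\delta\cW/\delta\alpha=1$ at $\alpha=\beta=1$. At this point let $Q(k)$ be the Fourier transform of $\delta^2\cW/\delta\beta\delta\alpha$, and $K(k)$ that of $\delta^2\cW/\delta\beta^2=\delta^2\cW/\delta\alpha^2$. Both are real and radial. The functions $Q-e^{-|k|^2}$ and $K$ are $\lesssim g$, together with their derivatives. Since $\cW(c^{-1}\beta,c\alpha)=\cW(\beta,\alpha)$, we have $Q(0)=1+K(0)$. For small $k$ define $\Omega_k\geq0$ by
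\begin{align*}
\cosh\Omega_k:=\frac{1+Q(k)^2-K(k)^2}{2Q(k)},\qquad\text{and set}\quad\omega_B(k):=\sqrt{|k|^4+2g|k|^2}.
\end{align*}

\begin{lem}
\label{Lem:Tree}
We have $K(0)=-g(1+o(1))$. The limit $c_*:=\lim_{k\to0}\Omega_k/|k|$ equals $\sqrt{2g}+O_\prec(\eps)$, and for $k\prec L^{-1}$
\begin{align*}
\Omega_k=\omega_B(k)+\big(c_*-\sqrt{2g}\big)|k|+O_\prec\big(\eps|k|^3\big).
\end{align*}
\end{lem}

\section{The many-body Equations}
\label{Sec:Many}
On the Fock space, with number operator $\cN$, let
\begin{align*}
T:=e^{-(H-E_N)+\mu(\cN-N)},\quad\alpha(x):=\sqrt\eps\,a_x,\quad\beta(x):=\sqrt\eps\,a_x^\dagger,\quad n_k:=\frac1N\sum_ie^{ikx_i}-\delta_{k,0}.
\end{align*}
Adding a particle in the constant mode shows $0\leq E_{n+1}-E_n\leq Cg$ for $n\leq2N$. Hence $\|T^t\|\leq e^{Cgt|n-N|}$ on the $n$-particle sector. We divide the torus into unit cells centered at the integer points. The following a priori bounds are proved in Appendix \ref{App:Apriori}.

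\begin{lem}
\label{Lem:Apriori}
The following holds on sectors with $N+O(1)$ particles.

(a) Let $\Pi$ be the indicator that no cell contains more than $C\rho$ particles. Then $\|(1-\Pi)T^{1/8}\|$ is negligible, and $\|\alpha(x_1)\cdots\alpha(x_m)T^t\Pi\|\leq C^m$ for all $m$ and $\frac18\leq t\leq1$.

(b) There is a $\delta>0$, independent of $\nu$, with the following property. Let $f,h$ be real functions with $C^2$-norms at most $g^{-10}$, supported in a common ball of radius $\lesssim1$, and let $Y$ be the real or imaginary part of $\beta(f)\alpha(h)-\int f\int h$. Then $\|\one(|Y|>N^{-2\delta})T^{1/2}\|$ is negligible.
\end{lem}

\subsection{Time-ordered Expectations}
We consider polynomials in commuting symbols $\alpha_t(x)$, $\beta_t(x)$ and $n_k(t)$, with $t\in\mathbb Z$. From now on a cell $z$ is a unit cell together with a time. The norm $\|F\|$ is the sum of the $L^2$-norms of the kernels of $F$ over all products of cells. For unit vectors $\varphi,\psi$ with $N$ particles and a monomial $F$ define
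\begin{align}
\label{Eq:Functional}
\Lambda(F):=\big\langle\varphi,TF_{t_+}TF_{t_+-1}\cdots TF_{t_-}T\psi\big\rangle,
\end{align}
where $F_t$ is the product of the factors with time $t$, in the order $\beta\cdots\beta\,\alpha\cdots\alpha\,n\cdots n$. Unless stated otherwise, all symbols stay away from the ends of the window $[t_-,t_+]$.

We call $F$ \emph{balanced} if in each monomial the $\alpha$'s can be paired with the $\beta$'s such that paired times differ by $O(g^{-1})$. We call it \emph{local} if moreover it contains no $n_k$ and all its fields lie within distance $\lesssim1$ in space and time. In \Eq{Eq:Functional} let the $\alpha$'s act on the factor $T^{1/2}$ to their right and the $\beta$'s on the one to their left. Since $T$ has a non-negative kernel and $|n_k|\leq2$, Lemma \ref{Lem:Apriori}(a) shows that $\Lambda$ is bounded on balanced monomials, uniformly in the positions. In particular $\Lambda(F)\lesssim\|F\|$.

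We turn $\cW$ into an operator on polynomials by substituting
\begin{align*}
\beta(x_i)\to\beta_t(x_i)+\eps\frac{\delta}{\delta\alpha_t(x_i)},\qquad\alpha(y_i)\to\alpha_{t-1}(y_i)+\eps\frac{\delta}{\delta\beta_{t-1}(y_i)},
\end{align*}
and by shifting, under the integral, each $n_k(t)$ by $N^{-1}\sum_{i=1}^me^{ikx_i}$. If the kernel is also multiplied by $\sum_ih(x_i,y_i)$, we call the result $\cW_t[h]$. In the same way $\delta\cW/\delta\beta(x)$ and $\delta\cW/\delta\alpha(x)$ give operators $\Phi_t(x)$ and $\overline\Phi_t(x)$. The kernels $-\partial_tW_m$ and $\nabla_wW_m$ of Lemma \ref{Lem:Kernels}(c) give $\cW^H_t$ and $\cW^P_t$.

\begin{lem}
\label{Lem:SD}
If $\cS F$ is balanced, then $\Lambda(\cS F)\lesssim g^M\|F\|$ for each of the following operators $\cS$, where $z$ is a cell with time $t$:
\begin{align}
\label{Eq:S1}
&\alpha_t(x)-\Phi_t(x),\qquad\beta_t(x)-\overline\Phi_{t+1}(x),\\
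\label{Eq:S2}
&\cW_t[\one_z(x)]-\cW_{t+1}[\one_z(y)]-\eps\int_z\Big(\alpha_t\frac\delta{\delta\alpha_t}-\beta_t\frac\delta{\delta\beta_t}\Big),\\
\label{Eq:S3}
&n_k(t)+\delta_{k,0}-L^{-3}\cW_t[e^{ikx}].
\end{align}
Moreover, inserting $H$, or $i$ times the total momentum $P$, between the times $t-1$ and $t$ amounts to applying $\rho\cW_t^H$, respectively $\rho\cW_t^P$, up to an error $\lesssim Ng^{M/2}\|F\|$.
\end{lem}
\begin{proof}
Singling out the block of the first particle in \Eq{Eq:Clusters} gives the exact identity
\begin{align}
\label{Eq:Exact}
\alpha(x_1)T=\sum_{m\geq1}\frac{e^{m\mu}\rho^{m-1}}{(m-1)!}\int W_m(1;x;y)\,\beta(x_2)\cdots\beta(x_m)\,T\,\alpha(y_1)\cdots\alpha(y_m),
\end{align}
where all variables except $x_1$ are integrated. Restoring the order prescribed in \Eq{Eq:Functional} produces the derivatives and shifts in $\Phi_t$. It remains to bound the terms with $m>M$.

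Before using \Eq{Eq:Exact}, insert $\Pi$ in the middle of the two neighboring factors $T$. This has a negligible effect on the left hand side and on any fixed number of terms on the right. By Lemma \ref{Lem:Kernels}(a) and Lemma \ref{Lem:Apriori}(a), the $m$-th term is then at most $N^{C\deg F}(Cg)^m\|F\|$. Here the power of $N$ accounts for the contractions with $F$ and for the fields of $F$ acting on the middle $T$. So the terms with $m>M_1$ contribute at most $g^M\|F\|$ if $M_1=M_1(\nu,\deg F)$ is large. For $M<m\leq M_1$ we use Lemma \ref{Lem:Kernels}(b) and the fact that contractions of $L^2$-kernels are in $L^2$.

The second operator in \Eq{Eq:S1} comes from the adjoint identity. Multiplying \Eq{Eq:Exact} by $f(x_1)\beta(x_1)$ and integrating gives \Eq{Eq:S3}. Comparing the insertions of $\int_z\beta\alpha$ on the two sides of $F_t$ gives \Eq{Eq:S2}. For the last statement we differentiate \Eq{Eq:Clusters}, single out the differentiated block, and use Lemma \ref{Lem:Kernels}(c).
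\end{proof}

A \emph{small factor} is an expression $\beta_t(x)\alpha_{t'}(x')-1$ with $|t-t'|+|x-x'|\lesssim1$, or a symbol $n_k(t)$. Let $\cI_j$ consist of the balanced polynomials written with $j$ small factors in each monomial; the norm refers to this representation. A local polynomial that vanishes at $\alpha=\beta=1$ lies in $\cI_1$. We decrease $\delta$ so that $\eps\leq N^{-4\delta}$.

\begin{lem}
\label{Lem:Small}
For $F\in\cI_j$ we have $\Lambda(F)\lesssim(N^{-\delta j}+g^M)\|F\|$.
\end{lem}
\begin{proof}
We use induction on $j$. Whenever we apply Lemma \ref{Lem:SD}, a term with $i\geq1$ derivatives or shifts carries a factor $\eps^i$ and has lost at most $i+1$ small factors. Such terms are covered by the induction hypothesis, and we omit them. By \Eq{Eq:S3} we may then assume that $F$ contains no $n_k$.

Let $\alpha^s,\beta^s$ be the fields mollified on the scale $g$. We call them, and their averages over distances $\lesssim1$, smooth. By \Eq{Eq:S1}, each of the differences
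\begin{align}
\label{Eq:Differences}
\alpha_t-\alpha_t^s,\qquad\beta_t-\beta^s_t,\qquad\alpha^s_t-p_1*\alpha^s_{t-1}
\end{align}
can be replaced by $g$ times a polynomial of norm $\lesssim1$ that vanishes at $\alpha=\beta=1$.

Modulo these differences, $\beta_t\alpha_{t'}-1$ is a sum of terms that each contain a smooth equal-time small factor. This is clear if $t'\geq t$. If $t'<t$, write $\alpha^s_{t'}=p_{t-t'}*\alpha^s_{t'}+D$. The first term equals $\alpha^s_t$ modulo \Eq{Eq:Differences}, and
\begin{align*}
\beta_tD=(\beta_t\alpha^s_{t'})(\beta^s_{t'}D)-\beta_tD\,(\beta^s_{t'}\alpha^s_{t'}-1),
\end{align*}
where $\beta^s_{t'}D$ is a difference of two smooth equal-time small factors. Mollifying the remaining fields as well, we can replace $F$ by $F^s+gF'$. Here $F'\in\cI_j$, while $F^s$ contains only smooth fields and has $j$ equal-time small factors. After $M$ repetitions it remains to bound $\Lambda(F^s)$.

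Let $Y$ be as in Lemma \ref{Lem:Apriori}(b), and let $\Theta$ be a product of smooth fields applied to $T^{1/2}\psi$. Each commutator of $Y$ with a smooth field costs $\eps g^{-C}$, so $\|Y^m\Theta\|\leq C_mN^{C'-2\delta m}$ with $C'$ independent of $m$. Hence $\one(|Y|>N^{-\delta})\Theta$ is negligible. On such vectors, therefore, a smooth equal-time small factor is bounded by $2N^{-\delta}$, and consequently a smooth field is bounded by $2$. Undoing the normal ordering costs $\eps g^{-C}$ for the loss of at most two small factors. This proves the claim.
\end{proof}

Both lemmata remain true, with the same $\eps$ and $\mu$, for $N'$ particles with $|N'/N-1|\leq N^{-2\delta}$, if $T$ is normalized in that sector. From now on $F\equiv G$ means that $\Lambda(F-G)=O(N^{-A})$ for all $\Lambda$. The exponent $A$ is fixed but as large as we like, and we omit such errors from the formulae.

\subsection{Gauge invariant Coordinates}
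Fix a smooth even bump function $\chi\geq0$ with integral one in the unit cell. Let $A_z$ and $B_z$ be the integrals of $\alpha$ and $\beta$ against its translate to $z$. Denote the unit vectors in time and space by $\mathbf e_0,\dots,\mathbf e_3$. We introduce coordinates $\xi_z=(\fe(z),u_z,\bar u_z)\in\mathfrak h:=\mathbb C^4\oplus L^2(z)\oplus L^2(z)$ by
\begin{align*}
A_{z+\mathbf e_j}=A_z\exp\fe_j(z),\qquad\alpha|_z=A_z(1+u_z),\qquad\beta|_z=A_z^{-1}(1+\bar u_z).
\end{align*}
They range over the linear space $\mathcal Y$ on which $\int\chi u_z=0$ and $\fe$ has zero circulation around every plaquette.

Writing $A_z^{-1}=B_z/(B_zA_z)$ and expanding to order $M$ in small factors makes $\xi_z$ a local polynomial in $\cI_1$. This defines $\Lambda$ on polynomials in $\xi$, which we norm by summing the $\mathfrak h^{\otimes n}$-norms of their kernels over the cells.

Conversely, a local polynomial is an entire function of $\xi$, and it lies in $\cI_j$ if its Taylor series starts at order $j$. Indeed, fix one cell $z$. By the identity $(B_zA_z)\beta\alpha=(\beta A_z)(B_z\alpha)$, the polynomial equals, modulo $\cI_j$, a polynomial in $B_z\alpha-1$ and $\beta A_z-1$. These variables are related to $\xi$ by an invertible analytic substitution.

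By Lemma \ref{Lem:Small} we may therefore compute with Taylor series as if the $\xi$ were exact coordinates. In particular, a linear form that vanishes on $\mathcal Y$ may be dropped from any product, since it is a combination of the constraints with coefficients bounded by a power of $N$.

Multiply the operators in \Eq{Eq:S1} by $B_z$ and $A_z$ respectively, and integrate them against a function in $L^2(z)$. By the chain rule and Lemma \ref{Lem:Kernels}(b), the resulting operators take the form
\begin{align}
\label{Eq:Form}
\sum_{i\geq0}\eps^ic_i(\xi)\,\partial^i,
\end{align}
and so do \Eq{Eq:S2} and the contribution of one cell to $\cW_t[h]$ for $h\lesssim1$. Here $\partial$ is a derivative in $\xi$ or $L^{-3}\partial/\partial n_k(t)$, and only cells within distance $\lesssim1$ are involved. The Taylor coefficients of the $c_i$ are maps of norm $\lesssim1$ between tensor powers of $\mathfrak h$, with the test function counted as one more factor. We call the linear term of $c_0$ the \emph{linear part}.

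The conservation of the particle number enters as follows. Summing \Eq{Eq:S2} against a finitely supported function $\lambda(z)$ gives
\begin{align}
\label{Eq:Ward}
\sum_{z,j}\big(\lambda(z+\mathbf e_j)-\lambda(z)\big)\mathcal J_j(z),
\end{align}
with translation covariant operators $\mathcal J_j(z)$ of the form (\ref{Eq:Form}). Indeed, the first two terms give $\sum_t\cW_t[\lambda_t(x)-\lambda_{t-1}(y)]$, and we telescope the difference along a lattice path. The third term is a derivative in $\log A_z$, which acts only on $\fe$.

To compute linear parts, write $\alpha=1+\theta+s$ and $\beta=1-\theta+s$, and let $\omega$ be the Fourier variable in time. Half the difference and half the sum of the linearized equations (\ref{Eq:S1}) are the two components of
\begin{align*}
\mathcal D\begin{pmatrix}\theta\\s\end{pmatrix},\qquad\mathcal D:=\begin{pmatrix}d_+&iQ\sin\omega\\iQ\sin\omega&d_-\end{pmatrix},\qquad d_\pm:=1\pm K-Q\cos\omega.
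\end{align*}
Up to a constant factor, the linear part of \Eq{Eq:Ward} is the first component tested against $\lambda$. Given test functions $\lambda,\zeta$, we use \Eq{Eq:Ward} for the cell average $\lambda^c$ of $\lambda$, and \Eq{Eq:S1} for the rest. This yields an operator $\cS(\lambda,\zeta)$ with $\cS(\lambda,\zeta)F\equiv0$, without constant term, and with linear part $\langle(\lambda,\zeta),\mathcal D(\theta,s)\rangle$. It is a sum of operators (\ref{Eq:Form}), whose total norm is controlled by the \emph{size}
\begin{align*}
\|\zeta\|+\|\lambda-\lambda^c\|+\|\nabla\lambda^c\|_{\ell^1}.
\end{align*}
Only differences of $\lambda$ appear here, and this is what prevents infrared divergences.

\section{Reduction to the slow Variables}
\label{Sec:Reduction}
Let $R_0:=g^2L$, $R:=N^{2\gamma}$ and
\begin{align*}
\sigma^2:=\frac1{NL}=\frac{\eps}{L^4}.
\end{align*}
We choose $c_0$ so small that $R^{10}\leq\min\{L,\rho\}$ and $(\rho a^3)^{\eta_0}\leq R^{-2}$. Averages on a scale $r$ are taken with a fixed smooth, even, non-negative profile supported within distance $r/10$, whose Fourier transform is therefore at least $\frac12$ at frequencies below $2/r$. We use two families of \emph{slow variables}.
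\begin{itemize}
\item The \emph{global} family consists of the time averages $\fn_k(t)$ of $n_k$ on the scale $R_0$, for $|k|\leq1/R_0$, and of the averages $v_j$ of $\fe_j$ over the torus, $j=1,2,3$. On $\mathcal Y$ the latter do not depend on time. We place them at the last time $t_+$, where they are never differentiated.
\item The \emph{local} family consists of the space-time averages $\bar\fe_j(z)$ of $\fe_j$ on the scale $R$.
\end{itemize}
By \Eq{Eq:S3} and \Eq{Eq:S1}, multiplication by $\fn_k(t)$ is equivalent to a sum of operators (\ref{Eq:Form}) of total norm $\lesssim1$ and without constant term. Its linear part is the corresponding average of $2s$.

\begin{lem}
\label{Lem:Linear}
Fix one of the two families, and let $l$ be a linear form in $\xi_z$ of norm at most one. On $\mathcal Y$, up to a negligible linear form, $l$ is the linear part of $\cS(\lambda,\zeta)$ plus that of a combination of slow variables. All coefficients depend linearly on $l$. The size of $(\lambda,\zeta)$ and the sum of the other coefficients are $\prec1$, even with the supremum over $l$ taken inside the sums. Everything is supported within time $\lesssim L$ of $z$ in the global case, and within distance $\prec R$ in the local case.
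\end{lem}
\begin{proof}
On configurations coming from fields $(\theta,s)$ we have $l=\langle f,\theta\rangle+\langle h,s\rangle$, where $f,h\in L^2$ are supported in five cells and $\int f=0$. Let $p=(\omega,k)$. By the properties of $Q$ and $K$,
\begin{align*}
\det\mathcal D=(1-Q+K)(1-Q-K)+2Q(1-\cos\omega)\geq cg\min\{1,|p|^2\}.
\end{align*}
Split off smoothly the part $(f_0,h_0)$ with $|p|\leq1/R_0$, respectively $|p|\leq1/R$. For the rest, obtain $(\lambda,\zeta)$ by inverting $\mathcal D$. Away from $p=0$ the inverse is a smooth bounded multiplier, whose blocks between cells decay rapidly. On a dyadic shell $|p|\asymp1/r$ we have $\hat f=O(|p|)$ and $d_+=O(|p|^2)$. Hence $\hat\zeta$ and $p\hat\lambda$ are $\prec1$ there, and each derivative in $p$ costs a factor $\lesssim r/g$. So each of the $O(\log N)$ shells contributes a size $\prec1$, and is negligible beyond distance $r/g^2$.

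In the global case we remove $f_0$ by dividing it by $d_+$ to get $\lambda$ if $k\neq0$, and by $iQ\sin\omega$ to get $\zeta$ if $k=0$. There are $\prec1$ modes $k$, we have $\hat f_0\prec L^{-1}$, and $d_+\asymp|p|^2\geq cL^{-2}$ for $k\neq0$. So the sizes are $\prec1$. The kernel of $1/d_+$ decays like $e^{-c|t|/L}$. What is left is $\langle h_1,s\rangle$, where $\|h_1\|\prec1$ and $\hat h_1$ is supported in $|p|\leq1/R_0$. Dividing by the Fourier transform of the profile expresses it through the $\fn_k(t)$. Finally, $\mathcal Y$ is spanned by the configurations considered so far and those given locally by $\theta=v\cdot x$, $s=0$. On the latter, the linear parts of $\cS(\lambda,\zeta)$ and of $\fn_k$ vanish. We therefore add the value of $l$ on them, which is a bounded linear function of $v$.

In the local case we remove $h_0$ by dividing it by $d_-\geq cg$ to get $\zeta$. What is left is $\langle f_1,\theta\rangle$ with $\hat f_1(0)=0$. So $f_1$ is the lattice divergence of a vector field of norm $\prec1$ with frequencies below $2/R$. Replacing this field by its cell averages, and $\theta$ by $\int_z\chi(\theta+s)$, gives a combination of the $\bar\fe_j$. The difference is a linear form in $\xi$ of norm $\prec1/R$, and we iterate.
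\end{proof}

Assign the \emph{weight} one to $\xi$ and to the slow variables, and the weight two to $\eps$. The letter $\cZ$ stands for any polynomial of bounded degree in the global slow variables whose coefficients have sum $\prec1$, and whose times are within $\lesssim L$ of those already present. For a product $Z$ of global slow variables, a \emph{contact term} is obtained by deleting $i\geq1$ densities from $Z$ and multiplying by $\sigma^{2i}\cZ$.

\begin{lem}
\label{Lem:Reduction}
Let $F$ be a polynomial in $\xi$ of bounded degree with $\|F\|\prec1$.

(a) For either family we have $F\equiv[F]$, where $[F]$ is a polynomial of bounded degree in $\eps$ and the slow variables, with coefficient sum $\prec1$ and range as in Lemma \ref{Lem:Linear}. The map $F\mapsto[F]$ is linear, commutes with lattice translations and with $x\mapsto-x$, and does not lower the weight. In weight one it is given by Lemma \ref{Lem:Linear}.

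(b) For the global family, $ZF\equiv Z[F]+\text{contact terms}$.

(c) Let $O$ be another such polynomial, and let $O(f)=\sum_xf(x)O_x$ be a combination of its spatial translates with $\sum|f|\prec1$ and $f\prec R^{-3}$. Then for the global family
\begin{align*}
O(f)F\equiv[O(f)]\,[F]+\eps R^{-3}\cZ.
\end{align*}
\end{lem}
\begin{proof}
Write a monomial as $l(\xi_z)G$ and apply Lemma \ref{Lem:Linear} to $l$. Since all maps involved are bounded between Hilbert spaces, this extends from product kernels to general ones. Using $\cS(\lambda,\zeta)G\equiv0$, we obtain three kinds of terms:
\begin{itemize}
\item a slow variable times $G$;
\item a polynomial of order at least two in $\xi$ times $G$;
\item terms $\eps^ic_i(\xi)\partial^iG$ with $i\geq1$.
\end{itemize}
Each has either a higher weight than $l(\xi_z)G$, or the same weight and fewer factors $\xi$. Monomials of sufficiently high weight are $\equiv0$ by Lemma \ref{Lem:Small}. So all factors $\xi$ disappear after a number of steps that does not depend on $\nu$, and each step costs a factor $\prec1$. Averaging the result with its mirror image proves (a).

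For (b) we run the same procedure in the presence of $Z$. The terms in which no density of $Z$ is shifted add up to $Z[F]$, and the shift of one $\fn_k$ is at most $C/(NR_0)\prec\sigma^2$.

For (c) we first reduce only the factors descending from $O_x$. The terms in which $F$ is never differentiated add up to $[O(f)]F$, and to these we apply (b), noting that $\sigma^2\leq\eps R^{-3}$. A derivative of $F$ carries a factor $\eps$, and it requires the operator (\ref{Eq:Form}) to lie within distance $\lesssim1$ of a cell of $F$. For a given term in the reduction of $O_0$ and a given monomial of $F$, this happens for $\lesssim1$ values of $x$. These terms thus have norm $\prec\eps R^{-3}$, and we reduce them as before.
\end{proof}

\section{Density Waves and their Energy}
\label{Sec:Waves}
In this section we use the global family. Let $0<|k|\leq1/R_0$ and
\begin{align*}
(\Delta_kw)(t):=\cosh\Omega_k\,w(t)-\tfrac12\big(w(t+1)+w(t-1)\big),
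\end{align*}
so that $\det\mathcal D$ is the symbol of $2Q\Delta_k$. Apply the row $L^2(-iQ\sin\omega,d_+)$ of the adjugate of $\mathcal D$ to the test function defining $\fn_k(t)$. This gives a pair $(\lambda,\zeta)$ of size $\prec1$, for which $\cS(\lambda,\zeta)$ has the same linear part as $QL^2\Delta_k\fn_k(t)$. Reducing the difference as in Lemma \ref{Lem:Reduction}(b) yields the wave equation
\begin{align}
\label{Eq:Wave}
Z\,L^2\Delta_k\fn_k(t)\equiv Z\cZ_t+\text{contact terms}.
\end{align}
The monomials of $\cZ_t$ have weight at least two. By translation covariance, each contains a density with non-zero momentum. We will invert $\Delta_k$ on intervals $[-t_1,t_1]$ with Dirichlet conditions, where its Green's function has $\ell^1$-norm at most $(\cosh\Omega_k-1)^{-1}\prec L^2$. Let $\Omega_*\asymp\sqrt g/L$ be the smallest of the $\Omega_k$.

A \emph{low eigenvector} is a normalized joint eigenvector $\psi$ of $H$ and $P$ whose excitation energy satisfies $\omega_\psi\leq C\Omega_*$. For two low eigenvectors let $\Lambda_{\varphi\psi}$ be the functional (\ref{Eq:Functional}) multiplied by $e^{\omega_\varphi(1+t_+)+\omega_\psi(1-t_-)}$, so that it does not depend on the window. We only use windows of length $O(\Omega_*^{-1}\log N)$, for which this factor is polynomial in $N$. Note also that $\Omega_*t\to0$ if $t\lesssim L$. If both vectors are the ground state $\Psi$, we write $\Lambda_0$.

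\subsection{Control of the slow Variables}

\begin{lem}
\label{Lem:Size}
Let $\varphi,\psi$ be low eigenvectors, and let $Z$ be a product of $j$ densities $\fn_k$ supported in $[-t_0,t_0]$. Then $\Lambda_{\varphi\psi}(Z)\prec e^{(\omega_\varphi+\omega_\psi)t_0}\sigma^j$.
\end{lem}
\begin{proof}
If the vectors in \Eq{Eq:Functional} are non-negative, then on functions of the densities $\Lambda$ is the expectation $\mathbb E$ in a positive path measure of mass at most one. Fix $m$. Let $q(s)$ be the supremum of $(\mathbb E|\fn_k(0)|^{2m})^{1/2m}$ over $k$ and over all such measures with window $[-s,s]$. It decreases in $s$, and $\fn_0=0$.

Let $t_1:=\lceil3/\Omega_*\rceil$. We write $|\fn_k(0)|^{2m}=Z\fn_k(0)$, and express $\fn_k(0)$ through $\fn_k(\pm t_1)$ and $\Delta_k\fn_k$. By H\"older's inequality and $\cosh3>10$, the boundary values contribute at most $\frac1{10}q(s)q(s+2t_1)^{2m-1}$.

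For the rest we use \Eq{Eq:Wave}. Each monomial of $Z\cZ_t$ contains $2m$ densities and a further factor $\eps$, $\fn$ or $v$. By Lemma \ref{Lem:Small}, a further density is at most $N^{-\delta/2}$ outside an event of negligible measure. Factors $v$ can be absorbed into the left vector, whose norm becomes $\lesssim N^{-\delta}$; we then replace this vector by its modulus. These monomials therefore contribute $o(1)q(s)^{2m}$. The contact terms are $\prec\sum_{i\geq1}\sigma^{2i}q(s)^{2m-1-i}$. Young's inequality now gives
\begin{align*}
q(s+2t_1)\leq\tfrac12q(s)+O_\prec(\sigma).
\end{align*}
Hence $q(s)\prec\sigma$ for $s=C\Omega_*^{-1}\log N$, with $C$ independent of $m$.

Now consider the path measure with vectors $|\varphi|,|\psi|$ and window $[-t_0,t_0]$. Since $|\psi|\leq e^{\omega_\psi s}T^s|\psi|$, it satisfies $\mathbb E|\fn_k(t)|^{2m}\prec N^C\sigma^{2m}$. As $m$ is arbitrary, H\"older's inequality proves the claim.
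\end{proof}

The variable $v$ is a winding number, and we show next that it vanishes.

\begin{lem}
\label{Lem:Winding}
For low eigenvectors, $\Lambda_{\varphi\psi}(v_j\cZ)$ is negligible.
\end{lem}
\begin{proof}
The diamagnetic inequality gives $H-2w\cdot P+N|w|^2\geq E_N$ for all $w$. So the momentum of $\psi$ satisfies $|P_\psi|/N\leq\sqrt{\omega_\psi/N}\prec\sigma$. If $t$ is earlier than all times in $Z$, Lemma \ref{Lem:SD} yields
\begin{align*}
iN^{-1}P_\psi\Lambda_{\psi\psi}(Z)=\Lambda_{\psi\psi}\big(Z\,L^{-3}\cW^P_t\big).
\end{align*}
On $\theta=v\cdot x$ the one-body term of $L^{-3}\cW_t^P$ has linear part $e^\mu v$, and the other terms are $\lesssim g^{1/2}|v|$. By reflection symmetry, $[L^{-3}\cW^P_t]$ has no constant term. Thus it equals $(1+o(1))v$, plus monomials containing a density, plus monomials of higher weight containing $v$.

We solve for $v$ and substitute repeatedly in $\Lambda_{\psi\psi}(v_j^{2m})$, using Lemma \ref{Lem:Reduction}(b) and counting each explicit factor $\sigma$ as having degree and weight one. No step lowers the degree, and each step either raises the weight or lowers the number of factors $v$. After finitely many steps only densities are left, and Lemma \ref{Lem:Size} gives $\Lambda_{\psi\psi}(v_j^{2m})\prec\sigma^{2m}$.

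Let $\mathbb Q$ be the Husimi measure of $\psi$, that is, the law of the classical field whose moments are the anti-normally ordered expectations. Normal and anti-normal symbols are related by $\exp(\eps\int\delta^2/\delta\alpha\delta\beta)$. This operator does not lower the weight, and it acts trivially on functions of $\fe$, which do not depend on $\beta$.

By Lemma \ref{Lem:Small}, outside an event of negligible probability we have $|\bar A_zA_{z'}-1|\leq N^{-\delta/2}$ for all equal or neighboring cells. There $v_j$ lies in $2\pi iL^{-1}\mathbb Z$, up to a negligible error. Since $\int|Lv_j|^{2m}\mathrm d\mathbb Q\prec(L\sigma)^{2m}$ for all $m$, we conclude that $\int|v_j|^2\mathrm d\mathbb Q$ is negligible. An anti-normally ordered operator is a compression of the multiplication by its symbol, so $\|v_j\psi\|$ is negligible as well. It remains to move one factor $v_j$ to the earliest time.
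\end{proof}

From now on we drop all factors $v$.

\subsection{Transitions between Eigenvectors}
Let $\psi_1=\Psi,\psi_2,\dots$ be an orthonormal basis of joint eigenvectors of $H$ and $P$, ordered by energy.

\begin{lem}
\label{Lem:Complete}
Fix $j$ and assume $c\,\Omega_*\leq\omega_{\psi_j}\leq C\Omega_*$. Then there are an $i$ with $\omega_{\psi_i}<\omega_{\psi_j}$ and a $k$ with $0<|k|\leq1/R_0$ such that $\sigma\prec|\langle\psi_i,n_k\psi_j\rangle|$.
\end{lem}
\begin{proof}
Write $\psi=\psi_j$. Suppose that, along a subsequence, all these matrix elements are at most $N^{-\eta}\sigma$ for some $\eta>0$. Let $G_\psi(t):=\Lambda_{\psi\psi}(\fn_k(t)\fn_{-k}(0))$ and $G:=G_\psi-G_\Psi$.

By Lemma \ref{Lem:SD}, the energy of $\psi$ is $N\Lambda_{\psi\psi}([L^{-3}\cW^H_0])$, and likewise for $\Psi$. In the difference the constant terms cancel, and the linear terms vanish by momentum conservation. Therefore
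\begin{align}
\label{Eq:Energy}
\omega_\psi\prec N\max_{k,\ t\lesssim L}|G(t)|+N\sigma^3.
\end{align}
Let $t_1:=\lceil\eta'\Omega_*^{-1}\log N\rceil$ with a small $\eta'>0$, and use \Eq{Eq:Wave} with $Z=\fn_{-k}(0)$. The constant part of the contact term is the same in both states, so
\begin{align*}
L^2\Delta_kG(t)\prec N^{C\eta'}(\eps+\sigma)\sigma^2\qquad\text{for }|t|\leq t_1.
\end{align*}
For $|t|\geq L$ the spectral decomposition writes $G_\psi(t)$ as a sum of non-negative terms proportional to $|\langle\psi_i,n_{\mp k}\psi\rangle|^2e^{-|t|(\omega_{\psi_i}-\omega_\psi)}$. The terms with $\omega_{\psi_i}\geq\omega_\psi$ do not increase in $|t|$, and there are fewer than $j$ others. Hence
\begin{align*}
G_\psi(\pm t_1)\leq G_\psi(\pm L)+CN^{C\eta'-2\eta}\sigma^2\prec\sigma^2,
\end{align*}
and the same holds for $G_\Psi$. For small $\eta'$, solving the Dirichlet problem gives $G(t)\prec N^{-\eta'}\sigma^2$ for $t\lesssim L$. By \Eq{Eq:Energy} we obtain $\omega_\psi\prec N^{-\eta'}/L$, which is a contradiction.
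\end{proof}

\begin{lem}
\label{Lem:Resonance}
Let $\varphi,\psi$ be low eigenvectors with $\omega:=\omega_\psi-\omega_\varphi>0$ and $\sigma\prec|\langle\varphi,n_k\psi\rangle|$, where $|k|\leq1/R_0$. Then $\Lambda_{\varphi\psi}(Z)\prec\sigma\eps/R$ for every product $Z$ of at least two densities with times $\lesssim L$. Furthermore, $\omega-\Omega_k\prec\eps/L$.
\end{lem}
\begin{proof}
We have $\Lambda_{\varphi\psi}(1)=0$ and $\Lambda_{\varphi\psi}(n_k(t))=e^{-\omega t}\langle\varphi,n_k\psi\rangle$. So \Eq{Eq:Wave} with $Z=1$ gives $\omega-\Omega_k\prec(\eps+\sigma)/L$, and it shows that the second claim follows from the first. The first claim follows from Lemma \ref{Lem:Size} if $Z$ has at least three factors. It also does if $L\geq\eps^{-1/3}$, since then $\sigma\leq\eps L^{-1/2}$.

Let therefore $L<\eps^{-1/3}$ and $G(t):=\Lambda_{\varphi\psi}(\fn_q(t)\fn_{q'}(0))$. We may assume that $q+q'=k$ and $q,q'\neq0$. Apply \Eq{Eq:Wave} to either factor; the contact terms are now $\prec\sigma^3$. Let $\mathsf S$ be the shift of $t$ by $r:=\lceil R_0\rceil$. Summing the two equations over $O(r)$ times, with weights of total mass $O(r^2)$, gives
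\begin{align*}
\prod_\pm\big(\mathsf S-e^{\pm r\Omega_q}\big)G\prec(\eps+\sigma)\sigma^2,\qquad\prod_\pm\big(\mathsf S-e^{r(-\omega\pm\Omega_{q'})}\big)G\prec(\eps+\sigma)\sigma^2.
\end{align*}

We claim that $L^{-3}\prec|\omega\pm\Omega_q\pm\Omega_{q'}|$ for all signs. The vectors $Lq/2\pi$ and $Lq'/2\pi$ are integer and of length $\prec1$. Hence $\big||k|\pm|q|\pm|q'|\big|$ is either zero or at least $N^{-o(1)}/L$. If it is zero, the cubic terms of $\omega_B$ leave a difference of order $g^{-1/2}|k||q||q'|$. Replacing $\omega$ and the $\Omega$'s by $\omega_B$ costs $O_\prec((\eps+\sigma)/L)=O_\prec(\eps^{1/3}L^{-3})$, so the claim follows.

The frequencies $\omega,\Omega_q,\Omega_{q'}$ are all $N^{o(1)}/L$. So at most one of the four differences between the roots is small, and the resultant of the two quadratic polynomials is at least $N^{-o(1)}L^{-2}$ in modulus. B\'ezout's identity gives
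\begin{align*}
G\prec L^2(\eps+\sigma)\sigma^2=\sigma\big(\eps^{3/2}+\eps L^{-2}\big)\prec\sigma\eps/R.
\end{align*}
\end{proof}

\section{The Speed of Sound}
\label{Sec:Sound}
It remains to compute $\omega$ to relative precision $o(\eps)$. Let $J_i:=\mathcal J_i(0)1$ be the components of the current in \Eq{Eq:Ward}, and let $\mathcal P_i:=[J_i]$ be their reductions with respect to the local family. These polynomials do not depend on the size of the torus.

Let $\mathbf c:=\Lambda_0(\fe(0))$. Its spatial components vanish by symmetry, and $\mathbf c_0\prec\eps$ by the global reduction. We linearize $\mathcal P_i$ at $\fe=\mathbf c$, and denote by $\ell_{ij}(p)$ the value of the linearization on $\fe_j(z)=e^{p\cdot z}$. Then $\ell=\ell^0+\ell^1$, where $\ell^0$ comes from the part of $\mathcal P_i$ of weight one, and the coefficients of $\ell^1$ have sum $\prec\eps$.

By Lemma \ref{Lem:Reduction}(c) and Lemma \ref{Lem:Size}, spatial averages hardly fluctuate:
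\begin{align}
\label{Eq:Covariance}
\Lambda_0\big(O(f)F\big)-\Lambda_0\big(O(f)\big)\Lambda_0(F)\prec\eps R^{-3}\|O\|\|F\|.
\end{align}

\subsection{Comparison with homogeneous States}

\begin{lem}
\label{Lem:Coefficients}
Let $c_s:=\sqrt{2g}\,\big(1+8\sqrt{\rho a^3/\pi}\big)$. Then
\begin{align*}
\ell(0)=-2\,\mathrm{diag}\big(c_s^{-2},1,1,1\big)+O_\prec(\eps/R).
\end{align*}
\end{lem}
\begin{proof}
Let $h:=R^{-1/2}$, and decrease $\delta$ so that $h\leq N^{-2\delta}$. We will use Markov's inequality: if a polynomial of bounded degree is $O(b)$ on an $o(h)$-dense subset of an interval of length $h$, its $j$-th derivative is $O(bh^{-j})$ there.

\emph{Step 1: Galilei invariance.} For $w\in\mathbb R^3$ with $|w|\leq h$ substitute, in a region of size $\prec R$,
\begin{align*}
\alpha_t(x)\to e^{w\cdot x+|w|^2t}\alpha_t(x+2wt),\qquad\beta_t(x)\to e^{-w\cdot x-|w|^2t}\beta_t(x+2wt).
\end{align*}
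The center of mass moves freely, so $W_m(1;x+2w;y)=e^{-w\cdot\sum(x_i-y_i)-m|w|^2}W_m(1;x;y)$. Thus the substitution preserves \Eq{Eq:S1} and the identities derived from it, and it changes small factors by $\lesssim h$. Hence $J_i\equiv\mathcal P_i$ also holds for the transformed functional $\Lambda_0^w$.

We compute the expectations in $\Lambda_0^w$. The substitution adds $(|w|^2,w)$ to $\fe$, and it translates and tilts the bump functions. The last two operations do not change the expectation, because $\Lambda_0$ is invariant under all translations and reflections. The expectations of $J_0$ and $J_j$ are those of $\cW_t[1]$ and $\cW_t[x^j-y^j]$ per volume. By \Eq{Eq:S3} and symmetry they equal $1$ and $-2w_j$. Finally, \Eq{Eq:Covariance} applied to each time slice of $\bar\fe$ allows us to replace $\bar\fe$ by its expectation. Evaluating $\mathcal P_i$ on constants, we obtain
\begin{align*}
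\mathcal P_0(\mathbf c_0+|w|^2,w)=1+O_\prec(\eps R^{-3}),\qquad\mathcal P_j(\mathbf c_0+|w|^2,w)=-2w_j+O_\prec(\eps R^{-3}).
\end{align*}
By Markov's inequality this determines the last three columns of $\ell(0)$.

In the same way, the ground states with $n$ particles, $|n/N-1|\leq h$, give
\begin{align}
\label{Eq:State}
\mathcal P_0(\mathbf c_0(n),0)=n/N+O_\prec(\eps R^{-3}),\qquad\mathcal P_j(\mathbf c_0(n),0)=O_\prec(\eps R^{-3}).
\end{align}
Here we use \Eq{Eq:Covariance} with the parameters $\eps$ and $\mu$ belonging to $n$. Changing these parameters only rescales the fields, and it leaves $\fe_0-\mu$ and $\fe_1,\fe_2,\fe_3$ unchanged.

The linearized equations have the solution $\theta=t$, $2s=Q(0)/K(0)$, so $\ell_{00}(0)=-g^{-1}(1+o(1))$. Consequently $\ell_{j0}(0)\prec\eps/R$, and we can invert the first relation in \Eq{Eq:State}:
\begin{align}
\label{Eq:Inverse}
\mu-\mathbf c_0(n)=\mathfrak m(n/N)+O_\prec(\eps R^{-3}).
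\end{align}
Here $\mathfrak m$ is a Taylor polynomial of bounded degree, which does not depend on the torus, and $\ell_{00}(0)=-1/\mathfrak m'(1)+O_\prec(\eps R^{-3})$.

\emph{Step 2: $\mathfrak m$ is the chemical potential.} We claim that
\begin{align}
\label{Eq:Josephson}
E_{n+1}-E_n-O_\prec(\eps R^{-2})\leq\mu-\mathbf c_0(n)\leq E_n-E_{n-1}+O_\prec(\eps R^{-2}).
\end{align}
By the rescaling just mentioned, it suffices to consider $n=N$. Let $f$ be the normalized indicator of a cube of side $\lceil R\rceil$, and set
\begin{align*}
D_t:=\sum_xf(x)\log\frac{A_{(t,x)}}{A_{(t,0)}},\qquad X_t:=A_{(t,0)}\Big(1+D_t+\frac12D_t^2\Big).
\end{align*}
Then $D_t$ is a linear form in $\fe$ of norm $\lesssim R$. Let $\bar X$ be the symbol of the adjoint. The part of $\bar X_tX_t$ of degree $j$ has norm $\lesssim R^j$, and $\Lambda_0$ is $\prec\eps^{j/2}$ on monomials of weight $j$. Up to terms of degree at least three, $\bar X_1X_0=\bar X_1X_1\exp(-\fe_0(f))$. Hence \Eq{Eq:Covariance} gives
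\begin{align*}
\langle X\Psi,TX\Psi\rangle=\Lambda_0(\bar X_1X_0)=\|X\Psi\|^2\big(1-\mathbf c_0+O_\prec(\eps R^{-2})\big).
\end{align*}
On $N-1$ particles $\|T\|=e^{E_N-E_{N-1}-\mu}$, which gives the second inequality in \Eq{Eq:Josephson}.

The first inequality follows in the same way from $\Lambda_0(X_1\bar X_0)=\langle X^\dagger\Psi,TX^\dagger\Psi\rangle$. Here $\|X^\dagger\Psi\|^2-\|X\Psi\|^2\prec\eps R^{-2}$, because $\partial X/\partial A_x=f(x)$ at $\xi=0$, so that the leading term of the commutator is $C\eps\sum f^2$.

Summing \Eq{Eq:Josephson} and using \Eq{Eq:Inverse}, we find
\begin{align}
\label{Eq:Integral}
\frac{E_n-E_N}{N}=\int_1^{n/N}\mathfrak m+O_\prec(\eps R^{-2}).
\end{align}

\emph{Step 3: The Lee-Huang-Yang formula.} We apply \Eq{Eq:Integral} at the same density on the torus of side $L':=L\lceil\rho^{10}\rceil$. The passage from periodic to Dirichlet conditions in \cite[Appendix A]{BaCS} gives
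\begin{align*}
(L'+3)^3e\big(n/(L'+3)^3\big)\leq E_n+Cn/L'\qquad\text{for all }n.
\end{align*}

Conversely, let $|\rho_0/\rho-1|\leq h/2$, and let $\mu_0$ be the slope of a supporting line of the convex function $e$ at $\rho_0$. Localize the translation invariant ground state at density $\rho_0$ on an arbitrarily large torus to a cube of side $L'-1$, in the sense of \cite{L}, with a boundary layer of width one. This gives a Fock space state in which $H-\mu_0\cN$ has expectation at most $L'^3(e(\rho_0)-\mu_0\rho_0+C\rho/L')$. So $E_n-\mu_0n$ obeys this bound for some $n$.

By \Eq{Eq:LHY} and convexity, $e(\rho_1)$ exceeds the supporting line by at least $cg\eps^{1/3}|\rho_1-\rho_0|$ if $|\rho_1/\rho_0-1|\geq\eps^{1/3}$. The two bounds therefore force $n=\rho_0L'^3(1+O(\eps^{1/3}))$ and $E_n=L'^3(e(n/L'^3)+O(\rho/L'))$.

These particle numbers are $o(h)$-dense. Markov's inequality, \Eq{Eq:Integral} and \Eq{Eq:LHY} now give
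\begin{align*}
\mathfrak m'(1)&=\frac{\mathrm d^2}{\mathrm dx^2}\Big|_{x=1}\frac g2\Big(x^2+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}\,x^{5/2}\Big)+O_\prec\Big(\frac\eps R\Big)\\
&=g\Big(1+16\sqrt{\rho a^3/\pi}\Big)+O_\prec\Big(\frac\eps R\Big)=\frac{c_s^2}{2}+O_\prec\Big(\frac\eps R\Big).
\end{align*}
\end{proof}

\begin{lem}
\label{Lem:Frequency}
Under the assumptions of Lemma \ref{Lem:Resonance},
\begin{align*}
\omega=\omega_B(k)\Big(1+8\sqrt{\rho a^3/\pi}\Big)+O_\prec\Big(\frac\eps{RL}\Big).
\end{align*}
\end{lem}
\begin{proof}
Write $\Lambda=\Lambda_{\varphi\psi}$. A translation by $z$ multiplies $\Lambda$ by $e^{p\cdot z}$, where $p=(-\omega,-ik)$. By Lemma \ref{Lem:Reduction}(c) and Lemma \ref{Lem:Resonance},
\begin{align*}
\Lambda\big(O(f)F\big)=\Lambda_0\big(O(f)\big)\Lambda(F)+\Lambda_0(F)\Lambda\big(O(f)\big)+O_\prec(\sigma\eps/R).
\end{align*}
Together with \Eq{Eq:Covariance}, this shows that $\Lambda$ is $\prec\sigma\eps/R$ on products of two or more factors $\bar\fe-\mathbf c$. Therefore
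\begin{align}
\label{Eq:Constitutive}
\Lambda(J_i)=\sum_j\ell_{ij}(p)\Lambda(\fe_j(0))+O_\prec(\sigma\eps/R).
\end{align}
Since $\fe$ has zero circulation, $\Lambda(\fe_j(0))=(e^{p_j}-1)\Theta$ for some number $\Theta$. The analogue of \Eq{Eq:Constitutive} for the contribution of one cell to \Eq{Eq:S3} gives $\langle\varphi,n_k\psi\rangle\prec|\Theta|/L+\sigma\eps/R$, and so $\sigma L\prec|\Theta|$. The conservation law (\ref{Eq:Ward}) thus yields
\begin{align*}
\mathfrak D(p):=\sum_{i,j}(e^{-p_i}-1)\ell_{ij}(p)(e^{p_j}-1)\prec\frac\eps{RL^2}.
\end{align*}

Split $\mathfrak D=\mathfrak D^0+\mathfrak D^1$ according to $\ell=\ell^0+\ell^1$, and let $\mathfrak q=\mathfrak q^0+\mathfrak q^1$ be the quadratic Taylor terms at zero. As $\ell$ has range $\prec R$, for arguments $\prec1/L$ we have
\begin{align*}
\mathfrak D^1-\mathfrak q^1\prec\eps RL^{-3},\qquad\nabla(\mathfrak D^0-\mathfrak q^0)\prec RL^{-2}.
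\end{align*}
The plane wave with exponent $p_k:=(-\Omega_k,-ik)$ solves the linearized equations, so $\mathfrak D^0(p_k)=0$ by Lemma \ref{Lem:Linear}. This holds for all small $k\in\mathbb R^3$. Hence $\mathfrak q^0(p_*)=0$ for $p_*:=(-c_*|k|,-ik)$.

By Lemma \ref{Lem:Resonance} and Lemma \ref{Lem:Tree}, $p-p_k\prec\eps/L$ and $p-p_*\prec(\eps+L^{-2})/L$. Using Lemma \ref{Lem:Coefficients}, and omitting errors $O_\prec(\eps/(RL^2))$, we obtain
\begin{align*}
0=\mathfrak D^0(p)-\mathfrak D^0(p_k)+\mathfrak q(p_*)=\frac{4c_*|k|}{c_s^2}(\omega-\Omega_k)+\frac{2(c_*^2-c_s^2)|k|^2}{c_s^2}.
\end{align*}
Thus $\omega=\Omega_k+(c_s-c_*)|k|+O_\prec(\eps/(RL))$. When we insert Lemma \ref{Lem:Tree}, the constant $c_*$ cancels and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Main}}
\label{Sub:Proof}
We return to the unit torus and assume $d\geq2$. We keep $N$ fixed and let the scaling parameter $s$ run through an interval $[\kappa_0,\kappa]$. With $b(s):=8\sqrt{\mathfrak a^3N^{3s-2}/\pi}$ define
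\begin{align*}
x_j(s):=\frac{E^{(j)}_{N,s}-E_{N,s}}{(1+b(s))\sqrt{16\pi\mathfrak aN^s}},\qquad y_j(s):=\frac{\lambda^{(j)}_{N,s}}{\sqrt{16\pi\mathfrak aN^s}},\qquad w(s):=b(s)N^{-\gamma(s)}.
\end{align*}
The function $w$ is increasing. The $x_j$ are continuous by the Feynman-Kac formula, since dilations act continuously on $L^1$.

Suppose that for some $s$
\begin{align}
\label{Eq:Bootstrap}
x_2(s)\geq\tfrac12y_2(s),\qquad x_d(s)\leq2y_d(s).
\end{align}
Then Lemma \ref{Lem:Complete} connects each of the first $d$ eigenvectors to the ground state by fewer than $d$ transitions, and Lemma \ref{Lem:Frequency} gives the energy of each transition. So for large $N$, uniformly in $s$, each $x_j(s)$ with $j\leq d$ lies within $w(s)$ of some $y_i(s)$.

It remains to match the indices. For fixed $i$ and large $N$, $y_i$ is an analytic function of $N^{-s}$. So each gap $y_{i+1}-y_i$ either vanishes identically or is $\asymp N^{-r_is}$ for some $r_i\in\mathbb N_0$. Fix $I\geq d$ with $r_I=0$, and choose $0<\kappa_0\leq\min\{\kappa,\frac1{40}\}$ such that $r_i\kappa_0<\frac14$ for all non-vanishing gaps with $i\leq I$.

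Call a gap with $i\leq I$ wide if it exceeds $C_1w(\kappa)$ at $s=\kappa$. If $C_1$ is large, a wide gap exceeds $4w(s)$ on all of $[\kappa_0,\kappa]$. By \Eq{Eq:Brooks} we have $x_j(\kappa_0)=y_j(\kappa_0)+O(N^{-1/4})$. So at $\kappa_0$ \Eq{Eq:Bootstrap} holds, and $x_j$ and $y_j$ lie on the same side of the midpoint of every wide gap.

As long as \Eq{Eq:Bootstrap} holds, no $x_j$ can cross such a midpoint. The gaps with $r_i=0$ are wide, so $x_j=y_j+o(1)$, and \Eq{Eq:Bootstrap} holds with strict inequalities. By continuity it therefore holds up to $s=\kappa$. There $x_j$ lies within $w(\kappa)$ of some $y_i$ that is separated from $y_j$ only by gaps that are not wide. Hence $|x_d(\kappa)-y_d(\kappa)|\leq(1+IC_1)w(\kappa)$, which is the assertion. \qed

\appendix

\section{Coefficients of the Cluster Expansion}
\label{App:Kernels}

\begin{proof}[Proof of Lemma \ref{Lem:Kernels}]
Let $\gamma_i$ be independent Brownian bridges from $y_i$ to $x_i$, and let $\zeta_{ij}:=1-\exp(-\int_0^tU(\gamma_i-\gamma_j))\in[0,1]$. The Feynman-Kac formula and the tree bound \cite{Pe} give
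\begin{align*}
|W_m|\leq\prod_ip_t(x_i-y_i)\sum_{\mathrm{trees}}\mathbb E\prod_{\{i,j\}\in\mathrm{tree}}\zeta_{ij}.
\end{align*}

For (a), delete at most $j-1$ edges such that each component contains exactly one path with a fixed endpoint. Integrating out a leaf without fixed endpoints gives at most $t\|U\|_1$, and there are $m^{m-2}\leq e^mm!$ trees.

For (b), we may assume, at negligible cost, that every path satisfies $|\gamma_i(s)-y_i|\leq(\sqrt s+a)\log N$ for all $s$, together with the analogous bound at the other end. If $|y_i-y_j|\geq Ca\log N$, two such paths can interact at a time $s\leq t/2$ only if $s\geq c|y_i-y_j|^2/\log^2N$. The density of $\gamma_j(s)$ is at most $Cs^{-3/2}$. So, given $\gamma_i$, the first half of the time interval contributes $\lesssim a/|y_i-y_j|$ to the expectation of $\zeta_{ij}$. For closer points this bound is trivial, and the second half is symmetric. We again remove the leaves one by one.

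For (c), the derivatives of order $r$ in $(t,w)$ of the $n$-particle heat kernel are bounded by $C_r^n$. This follows from $|P|^2\leq nH$ and $\|e^{-H/8}\|_{L^2\to L^\infty}\leq C^n$. Inverting \Eq{Eq:Clusters}, the derivatives of $W_m$ are bounded by $C_r^mm!$. We now apply the Landau-Kolmogorov inequality, pointwise for (b) and in $L^1$ for (a). It loses a factor $C_r^mN^{Cm/r}$, which is at most $g^{-m/4}$ for $r=r(\nu)$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Tree}]
Fix $m$ and bounded momenta $q_i,q_i'$. Let
\begin{align*}
u_B(t,x):=\int W_{|B|}(t;x;y)\,e^{i\sum_Bq'_iy_i}\,\mathrm dy,\qquad\widehat W_m:=L^{-3}\int e^{-i\sum q_ix_i}u\,\mathrm dx,
\end{align*}
where $u:=u_{\{1,\dots,m\}}$. For $0<t\leq1$, the proof of (b) with free Brownian motions shows that, up to negligible errors, $u$ is supported on configurations of diameter $\lesssim1$ and $u\lesssim\sum_{\mathrm{trees}}\prod\min\{1,a/r_{ij}\}$, where $r_{ij}:=|x_i-x_j|$. Furthermore,
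\begin{align}
\label{Eq:Hierarchy}
(\partial_t+H)u=-\sum_{i<j}U(x_i-x_j)\sum_{B\ni i,\ B\not\ni j}u_Bu_{B^c}.
\end{align}

Let $f$ be the zero energy scattering solution of $U$, smoothly modified at distances of order one so that it equals one for $|x|\geq1$. Then
\begin{align*}
0\leq1-f\leq\frac{Ca}{|x|},\quad|\nabla f|\leq\frac{Ca}{|x|^2},\quad|(-2\Delta+U)f|\leq Ca,\quad\int Uf=8\pi a.
\end{align*}
We test \Eq{Eq:Hierarchy} against $L^{-3}e^{-i\sum q_ix_i}\prod_{i<j}f(x_i-x_j)$. On this function $H$ acts as multiplication by $\sum|q_i|^2$, up to terms bounded by $CL^{-3}ar_{ij}^{-2}$ or $CL^{-3}a^2r_{ij}^{-2}r_{il}^{-2}$. In the relative coordinates these singularities are locally in $L^p$ for all $p<\frac32$, while $u$ has $L^{p'}$-norm $\lesssim a^{m-1-\eta}$, with $\eta\to0$ as $p\to\frac32$. So these terms contribute $O_\prec(a^m)$.

By the Cauchy-Schwarz inequality, the same bound holds for the error made in replacing by one every factor $f$ that does not multiply its own $U$. The Fourier transform of $Uf$ is $8\pi a+O(a^3)$ at bounded momenta. Thus, after integration in time,
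\begin{align}
\label{Eq:ODE}
\partial_t\widehat W_m=-\sum_i|q_i|^2\widehat W_m-8\pi a\sum_{i<j}\sum_{B\ni i,\ B\not\ni j}\widehat W_B\widehat W_{B^c}+O_\prec(a^m),
\end{align}
where $q_i$ and $q_j$ are adjusted so that momentum is conserved in each block. This system is triangular, so $\widehat W_m$ is within $O_\prec(a^m)$ of the solution without error terms.

The generating function $\cW^0$ of that solution, with $e^{mgt}$ in place of $e^{m\mu}$, is a formal power series in $g$. It satisfies
\begin{align*}
\partial_t\cW^0=\int(\Delta\beta+g\beta)\frac{\delta\cW^0}{\delta\beta}-\frac g2\int\beta^2\Big(\frac{\delta\cW^0}{\delta\beta}\Big)^2,\qquad\cW^0|_{t=0}=\int\beta\alpha.
\end{align*}
The characteristics of this Hamilton-Jacobi equation are
\begin{align*}
\dot\alpha=(\Delta+g-g\beta\alpha)\alpha,\qquad-\dot\beta=(\Delta+g-g\beta\alpha)\beta,
\end{align*}
and along them the two derivatives of $\cW^0$ at $(\beta_t,\alpha_0)$ are $\alpha_t$ and $\beta_0$. The constant characteristic $\alpha=\beta=1$ shows that $\mu=g+O_\prec(\eps)$. Linearizing around it gives, with $\omega_B=\omega_B(k)$,
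\begin{align*}
Q^0=\Big(\cosh\omega_B+(|k|^2+g)\frac{\sinh\omega_B}{\omega_B}\Big)^{-1},\qquad K^0=-g\frac{\sinh\omega_B}{\omega_B}Q^0.
\end{align*}
These satisfy $1+(Q^0)^2-(K^0)^2=2Q^0\cosh\omega_B$. They are analytic in $g$, so the truncation at $m=M$ is negligible.

Hence $Q-Q^0$ and $K-K^0$ are $\prec\eps$ for bounded $k\in\frac{2\pi}L\mathbb Z^3$. All their derivatives are $\prec1$, so by interpolation they are $\prec\eps$ in $C^4$ of the unit ball. Finally, $\cosh\Omega_k-\cosh\omega_B(k)$ is smooth, radial and zero at $k=0$. It therefore equals $\eps'|k|^2+O_\prec(\eps|k|^4)$ with a constant $\eps'\prec\eps$, which gives the claim.
\end{proof}

\section{A priori Condensation}
\label{App:Apriori}
In this appendix we prove Lemma \ref{Lem:Apriori}. It suffices to consider $N$ particles. Let $H':=H-E_N$, and let $S:=g^{-1/2}$ be the healing length.

\subsection{Upper Bounds on the Density}
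For a cube $\mathcal C$ of side $S$, let $\cN_{\mathcal C}$, $\mathcal K_{\mathcal C}$ and $\mathcal U_{\mathcal C}$ denote the number of particles in $\mathcal C$, their kinetic energy, and the energy of the interactions they take part in. We claim that
\begin{align}
\label{Eq:Local}
g\cN_{\mathcal C}+\mathcal K_{\mathcal C}+\mathcal U_{\mathcal C}\leq C(\rho S+H').
\end{align}
Localize a given state \cite{L} with a smooth quadratic partition of unity whose first function is one near $\mathcal C$ and supported in $3\mathcal C$. Removing $j$ particles lowers the ground state energy by at most $Cgj$. By the IMS formula and $U\geq0$, the inner state therefore has energy at most $\langle H'\rangle+Cg\langle\cN_{3\mathcal C}\rangle$. By the Lieb-Yngvason bound and superadditivity, $j$ particles in $3\mathcal C$ have energy at least $C_1gj-C_2\rho S$, where $C_1$ can be chosen arbitrarily large. Taking the cube that maximizes $\langle\cN_{\mathcal C}\rangle$ bounds the first term in \Eq{Eq:Local}. The other two are bounded by the inner energy.

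Next let $Y:=\eps S^{-3}\sum_if(x_i/S)^2$ for a smooth bump function $f$. Then $|\nabla Y|^2\leq C\eps Y$, and $Y\leq C+C\eps H'$ by \Eq{Eq:Local}. Differentiating the norm of $e^{t\sqrt\rho\,Y}T^t\psi$ in $t$, as in \cite{D}, gives $\|e^{\sqrt\rho\,Y}T\|\leq e^{C\sqrt\rho}$. So if $\Pi_S$ is the indicator that no cube of side $S$ contains more than $C\rho S^3$ particles, then $\|(1-\Pi_S)T\|\leq e^{-c\sqrt\rho}$.

Since $U\geq0$, the Feynman-Kac formula gives the pointwise bound
\begin{align*}
|\alpha(x)T^t\psi|\leq e^{\mu t}\,T^t\alpha\big(p_t(x-\cdot)\big)|\psi|.
\end{align*}
For $t\leq1$ this yields the second claim in Lemma \ref{Lem:Apriori}(a). For $t=1/g$ it yields $\|\alpha(x_1)\cdots\alpha(x_m)T^{1/g}\Pi_S\|\leq C^m$ for all $m$. This bounds the factorial moments of the particle number in a cell, and $m=\lceil\rho\rceil$ gives $\|(1-\Pi)T^{1/g}\Pi_S\|\leq e^{-c\rho}$. Hence $\|(1-\Pi)T^{2/g}\|\leq e^{-c\sqrt\rho}$. By the three lines theorem $\|(1-\Pi)T^{1/8}\|\leq e^{-cg\sqrt\rho}$, which completes the proof of (a). In particular, Lemma \ref{Lem:SD} is now available.

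\subsection{Almost conserved Observables}
To prove (b), we work until the last paragraph in the units belonging to an auxiliary small exponent $\nu_1$, fixed independently of $\nu$. The symbols $g$, $\eps$, $S$ and $T$ refer to these units. We take $\nu_1$ so small that the powers of $g^{-1}$ occurring below are harmless next to powers of $\eps$.

Call $Y=\eps\,\mathrm d\Gamma(q)$ \emph{tame} if $q=q^\dagger$ is a multiplication operator or an integral operator whose function or kernel has $C^2$-norm at most $g^{-C}$ and is supported in a union $\mathcal B$ of two balls of radius $g^{-C}$. We allow additive constants.

\begin{lem}
\label{Lem:Tame}
Let $Y$ be tame and $1\leq t\leq1/g$.

(i) $\|[Y,T]\|\leq C\eps^{1/4}$.

(ii) If $Y\leq\tau H'$ with $\tau\geq1$, then $\|\one(Y>b)T^t\|\leq Ce^{-bt/(2\tau)}$, up to a negligible error.

(iii) If $Y_+\leq D(1+H')$, then $Y\leq2\|Y_+^{1/2}T^t\|^2+4DtH'$.
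\end{lem}
\begin{proof}
Let $\widetilde H:=H'+N^2\one(\cN_{\mathcal B}>\rho g^{-C})$, with $\mathcal B$ slightly enlarged. By Duhamel's formula and Lemma \ref{Lem:Apriori}(a), $e^{-t\widetilde H}-T^t$ is negligible.

The real part of $e^{\lambda Y}\widetilde He^{-\lambda Y}-\widetilde H$ consists of the even multiple commutators of $\lambda\eps q$ with $-\Delta$, and of $\lambda\eps(q_1+q_2)$ with $U$. For an integral operator we have $q_1Uq_1\leq ag^{-C}\one_{\mathcal B}\otimes\one_{\mathcal B}$. By the Cauchy-Schwarz inequality and \Eq{Eq:Local}, this real part is therefore bounded by
\begin{align*}
\lambda^2\eps^2g^{-C}\big(\cN_{\mathcal B}+\mathcal U_{\mathcal B}+a\cN_{\mathcal B}^2\big)\leq\lambda^2\eps g^{-C'}(1+\widetilde H)\leq g+\tfrac12\widetilde H
\end{align*}
for $|\lambda|\leq\eps^{-1/4}$. Thus $e^{\lambda Y}e^{-\widetilde H}e^{-\lambda Y}$ is bounded on this disc, and Cauchy's estimate gives (i). For (ii), differentiate the norm of $e^{tY/(2\tau)}e^{-t\widetilde H}\psi$. For (iii), write $1=T^t+(1-T^t)$ and use $(1-T^t)^2(1+H')\leq2tH'$.
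\end{proof}

Let $\psi$ be a unit vector, and let $\mathbb E$ refer to the Husimi measure of $T^t\psi$, where $6g^{-2/3}\leq t\leq1/g$. Its mass is at most one. We study the random field $\cA(x):=\alpha(\chi(\cdot-Sx))$, in which lengths are measured in units of $S$.

Changing the ordering of smooth fields costs $\eps g^{-C}$. Hence second moments of polynomials in bilinear expressions of $\cA$ agree with the corresponding operator expectations up to $\eps^c$. In particular, if $\mathcal V$ is the Bargmann isometry, $Y$ a tame integral operator and $Y^{\mathrm{cl}}$ its symbol, then $\|Y^{\mathrm{cl}}\mathcal V-\mathcal VY\|\leq\eps^c$ on $\{\cN_{\mathcal B}\leq\rho g^{-C}\}$. On this subspace Sylvester's equation gives
\begin{align*}
\|\one(Y^{\mathrm{cl}}>y+b)\,\mathcal V\,\one(Y\leq y)\|\leq\eps^c/b.
\end{align*}
So tail bounds for $Y$ carry over to $Y^{\mathrm{cl}}$.

\subsection{Local Condensation}
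Below, a \emph{large ball} has radius $\log^2N$, and the exponent $c>0$ may decrease from line to line.

\emph{Step 1: Bounds.} On a given large ball, outside an event of measure $\lesssim g^c$,
\begin{align}
\label{Eq:Bounds}
|\cA|\leq C,\qquad\int_{B(x,1)}|\nabla\cA|^2\leq C,\qquad\int_{B(x,C)}|\cA|^2\geq c.
\end{align}
The first bound follows from Lemma \ref{Lem:Apriori}(a) and Sobolev's inequality on each cell. The second follows from \Eq{Eq:Local} and Lemma \ref{Lem:Tame}(ii).

For the third, note that $E_n/n$ is increasing, so that $E_{n+1}-E_n\geq cg$ for $N\leq n\leq2N$ by the Lieb-Yngvason bound. Add $\lceil1/g\rceil$ particles to an arbitrary state, all in a smooth orbital of radius $C_1S$. Symmetrization is not needed, since the bosonic ground state energy is the absolute one. This gives $c-CC_1^{-2}-CY\leq H'+o(1)$, where $Y$ is $\eps$ times a local average of the density. By \Eq{Eq:Local}, such an average differs from the corresponding average of $|\cA|^2$ by at most $Cg^{1/2}(1+H')$. We choose $C_1$ large and apply Lemma \ref{Lem:Tame}(ii).

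\emph{Step 2: Equations.} Let $\mathcal R:=(\Delta-|\cA|^2)\cA$. Let $f,h$ be real functions and $\mathbf F$ a real vector field, each of $C^4$-norm at most one and supported in some large ball. We claim that
\begin{align}
\label{Eq:GP}
\mathbb E\big|\bar\cA(f)\mathcal R(h)-\bar{\mathcal R}(f)\cA(h)\big|^2+\mathbb E\Big|\int\mathbf F\cdot\mathrm{Im}\,\bar\cA\nabla\cA\Big|^2\lesssim g^c.
\end{align}
By Lemma \ref{Lem:Tame}(i), it suffices to bound the two operators between two factors $T^{t/2}$.

Let $j$ be the unsmeared current tested against $\mathbf F(\cdot/S)$. The diamagnetic inequality gives $\pm j\leq g^{-1}H'+g\sum_i|\mathbf F(x_i/S)|^2$, and hence $\pm\eps gj\lesssim g^{1/2}(1+H')$. By \Eq{Eq:Local}, the error made in smearing the fields with $\chi$ obeys the same bound. This handles the second term.

For the first term, observe that inside $\Lambda$ any field can be moved by $\lesssim1$ in space and by one step in time at a cost $\lesssim g^{1/3}$. Indeed, $s$ applications of \Eq{Eq:S1} replace $\alpha_0$ by $p_s*\alpha_{-s}$ with an error $\lesssim gs$. The heat kernels for two neighboring points differ by $\lesssim s^{-1/2}$ in $L^1$, and we take $s=\lceil g^{-2/3}\rceil$. The same applies to $\beta$.

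Now Lemma \ref{Lem:Tame}(i) gives
\begin{align*}
\Lambda\big(\bar\cA_1(f)\cA_1(h)-\bar\cA_0(f)\cA_0(h)\big)\lesssim\eps^{1/4}.
\end{align*}
We apply \Eq{Eq:S1} to $\cA_1(h)$ and to $\bar\cA_0(f)$. Up to errors $\lesssim g^2$, the one-body terms leave $g\bar\cA_1(f)\cA_0(\Delta h)-g\bar\cA_1(\Delta f)\cA_0(h)$, and only the two-body terms remain besides. By \Eq{Eq:ODE}, the kernel $\rho W_2$ with one variable fixed has integral $-g+O(g^2)$. Moving the fields together and dividing by $g$ proves \Eq{Eq:GP}.

By \Eq{Eq:Bounds} there is an $f$, from a fixed finite family, with $|\cA(f)|\geq c$. The number $m:=-\bar{\mathcal R}(f)/\bar\cA(f)$ is bounded. Summing \Eq{Eq:GP} over a Fourier basis shows that, outside an event of measure $\lesssim g^c$,
\begin{align}
\label{Eq:Approximate}
\big(\Delta+m-|\cA|^2\big)\cA\lesssim g^c,\qquad\mathrm{Im}\,\bar\cA\nabla\cA\lesssim g^c\qquad\text{in }H^{-10}
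\end{align}
of the large ball. The same holds, with the same $m$, on any second large ball.

\emph{Step 3: Absence of zeros.} Fix a smooth compactly supported $f\geq0$ with integral one, and let $Y:=\eps S^{-3}\sum_if(x_i/S)$. We claim that for $t=6g^{-2/3}$ and some $c_1>0$ independent of $f$,
\begin{align}
\label{Eq:No_Zeros}
\big\|(c_1-Y)_+^{1/2}T^t\big\|\longrightarrow0.
\end{align}
This operator has a non-negative kernel, so it suffices to consider a sequence of vectors $\psi\geq0$. By \Eq{Eq:Bounds}, the laws of $\cA$ converge in $L^2_{\mathrm{loc}}$ along a subsequence. By \Eq{Eq:GP}, the limit is concentrated on solutions of $(\Delta+m-|\cA|^2)\cA=0$ on $\mathbb R^3$, with real $|m|\leq C$, which satisfy \Eq{Eq:Bounds} and $\mathrm{Im}\,\bar\cA\nabla\cA=0$. Such a solution is real analytic, and hence real up to a constant phase. In particular, $|\cA|^2$ determines $\bar\cA(x)\cA(y)$.

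For $f_1,f_2\geq0$ the operator $\bar\cA(f_1)\cA(f_2)$ has a non-negative kernel. Take its expectation in $G\,T^t\psi$, where $G$ is a non-negative polynomial in finitely many averages of the density. By Step 1 and Lemma \ref{Lem:Tame}(i), these averages may be replaced by those of $|\cA|^2$. In the limit we get $\mathbb E[G^2\bar\cA(f_1)\cA(f_2)]\geq0$.

Since $\bar\cA(f_1)\cA(f_2)$ is a function of $|\cA|^2$, it is almost surely non-negative. So $|\cA|$ itself solves the equation. Harnack's inequality and \Eq{Eq:Bounds} give $|\cA|^2\geq c_1$, which proves \Eq{Eq:No_Zeros}. By Lemma \ref{Lem:Tame}(iii) and (ii), for $t=g^{-3/4}$ we may now add the bound $\int f(\cdot-x)|\cA|^2\geq c_1/2$ to \Eq{Eq:Bounds}.

\emph{Step 4: Rigidity.} Let $t=g^{-3/4}$, and let $\tilde\cA$ be $\cA$ mollified on the scale $g^{c'}$, with $c'>0$ small. By \Eq{Eq:Bounds}, $\tilde\cA-\cA\lesssim g^c$ in $L^2$. By \Eq{Eq:Approximate}, $\Delta\tilde\cA$ is bounded, so that $\tilde\cA$ is bounded in $C^{1,1/2}$. It satisfies the first estimate of \Eq{Eq:Approximate} in $L^2$ and, by interpolation, the second one uniformly.

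Choosing $f$ in Step 3 narrow enough, we obtain $u:=|\tilde\cA|\geq c$. So the phase of $\tilde\cA$ has gradient $\lesssim g^c$, and with $m_1:=\mathrm{Re}\,m$ we have $(\Delta+m_1-u^2)u\lesssim g^c$ in $L^2$. Averaging over the ball shows that $m_1\geq c$. The equation can be written as
\begin{align*}
\big(-\Delta+u(u+\sqrt{m_1})\big)(u-\sqrt{m_1})\lesssim g^c.
\end{align*}
The potential is bounded below by a positive constant, so the maximum principle gives $u-\sqrt{m_1}\lesssim g^c$ on the ball of half the radius.

The same holds on any second ball. Averaging over its position, the mean of $|\cA|^2$ over the torus differs from $m_1$ by $\lesssim g^c$, outside an event of measure $\lesssim g^c$. On the other hand, this mean is close to one, because $0\leq1-N^{-1}\mathrm d\Gamma(\hat\chi^2)\leq CH/N$ and $E_N\leq CgN$. Thus, outside such an event, $\cA$ is within $\lesssim g^c$ of a constant of modulus one in $L^2(B(0,1))$.

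Finally let $\nu\ll\nu_1$, and let $Y$ be as in Lemma \ref{Lem:Apriori}(b). In units of the healing length, its test functions are supported in the unit ball and have $C^2$-norms at most $N^{C\nu}$. Smearing with $\chi$ changes them by at most $N^{C\nu}g^{1/2}$ in $L^2$. Step 4 therefore gives $\|YT^{g^{-3/4}}\|\leq g^c$, and Lemma \ref{Lem:Tame}(iii) gives
\begin{align*}
\pm Y\leq2g^c+N^{C\nu}g^{-3/4}H'.
\end{align*}
We may assume $c\leq\frac1{10}$. By Lemma \ref{Lem:Tame}(ii), $\|\one(|Y|>3g^c)T^t\|$ is negligible for $t=g^{-9/10}$. This time is shorter than half a time step of the units belonging to $\nu$, which has length $\asymp N^{-\nu}/g$. This proves Lemma \ref{Lem:Apriori}(b) with $\delta=c\nu_1/4$. \qed

\begin{thebibliography}{BBCOS}
\small
\bibitem[BBCOS]{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, Lee-Huang-Yang energy for dilute Bose gases: an upper bound for general potentials, arXiv:2609.25314.
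\bibitem[BaCS]{BaCS} G. Basti, S. Cenatiempo, B. Schlein, A new second order upper bound for the ground state energy of dilute Bose gases, Forum Math. Sigma 9 (2021), arXiv:2101.06222.
\bibitem[Bel]{Bel} S. T. Beliaev, Energy spectrum of a non-ideal Bose gas, Sov. Phys. JETP 7 (1958), 299.
\bibitem[BBCS]{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, Bogoliubov theory in the Gross-Pitaevskii limit, Acta Math. 222 (2019).
\bibitem[B]{B} N. N. Bogoliubov, On the theory of superfluidity, J. Phys. (USSR) 11 (1947).
\bibitem[BPS]{BPS} L. Bo{\ss}mann, S. Petrat, R. Seiringer, Asymptotic expansion of low-energy excitations for weakly interacting bosons, Forum Math. Sigma 9 (2021), arXiv:2006.09825.
\bibitem[BCS]{BCS} C. Brennecke, M. Caporaletti, B. Schlein, Excitation spectrum for Bose gases beyond the Gross-Pitaevskii regime, Rev. Math. Phys. 34 (2022), arXiv:2104.13003.
\bibitem[Br]{Br} M. Brooks, Diagonalizing Bose gases in the Gross-Pitaevskii regime and beyond, arXiv:2310.11347.
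\bibitem[D]{D} E. B. Davies, Heat Kernels and Spectral Theory, Cambridge University Press, 1989.
\bibitem[DP]{DP} J. Derezi\'nski, L. Pettinari, Phonon dispersion relation in weakly coupled Bose gas beyond Bogoliubov approximation, arXiv:2610.27810.
\bibitem[FS]{FS} S. Fournais, J. P. Solovej, The energy of dilute Bose gases II: the general case, Invent. Math. 232 (2023), arXiv:2108.12022.
\bibitem[GN]{GN} J. Gavoret, P. Nozi\`eres, Structure of the perturbation expansion for the Bose liquid at zero temperature, Ann. Phys. 28 (1964).
\bibitem[G]{G} J. Ginibre, Reduced density matrices of quantum gases I, J. Math. Phys. 6 (1965).
\bibitem[KL]{KL} C. Kipnis, C. Landim, Scaling Limits of Interacting Particle Systems, Springer, 1999.
\bibitem[LHY]{LHY} T. D. Lee, K. Huang, C. N. Yang, Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties, Phys. Rev. 106 (1957).
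\bibitem[L]{L} M. Lewin, Geometric methods for nonlinear many-body quantum systems, J. Funct. Anal. 260 (2011).
\bibitem[LSSY]{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, The Mathematics of the Bose Gas and its Condensation, Birkh\"auser, 2005.
\bibitem[Pe]{Pe} O. Penrose, Convergence of fugacity expansions for classical systems, in: Statistical Mechanics: Foundations and Applications, Benjamin, 1967.
\bibitem[Po]{Po} V. N. Popov, Functional Integrals in Quantum Field Theory and Statistical Physics, Reidel, 1983.
\bibitem[S]{S} R. Seiringer, The excitation spectrum for weakly interacting bosons, Comm. Math. Phys. 306 (2011).
\bibitem[YY]{YY} H.-T. Yau, J. Yin, The second order upper bound for the ground energy of a Bose gas, J. Stat. Phys. 136 (2009).
\end{thebibliography}

\end{document}
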